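\documentclass[leqno,11pt]{amsart}
\usepackage{geometry,times,amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\bP{\mathbf P}
\def\cA{\mathcal A}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cO{\mathcal O}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\nab{\nu_{\alpha,\beta,H}}
\def\db{\bar\Delta_H}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[The Bayer--Macr\`i--Toda inequality for hypersurfaces]{On the Bayer--Macr\`i--Toda inequality for the quintic threefold and other hypersurfaces}
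\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Li's Bogomolov--Gieseker type inequality for the third Chern character of tilt-semistable objects on a smooth quintic threefold. The proof projects the threefold to $\bP^3$. It needs no Clifford type bound and no improvement of the classical Bogomolov inequality. It also removes the restriction on the parameters and works in every degree, so the conjecture of Bayer, Macr\`i and Toda holds for all smooth hypersurfaces in $\bP^4_\C$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bayer, Macr\`i and Toda \cite{BMT} proposed to construct Bridgeland stability conditions \cite{Bri} on a projective threefold by tilting the category of coherent sheaves twice. Their construction depends on a conjectural upper bound for the third Chern character of tilt-semistable objects, which was recast as a quadratic inequality in \cite[Conjecture 4.1]{BMS}. The conjecture fails on some threefolds \cite{Sch}. It holds on $\bP^3$ \cite{Mac} and on Fano threefolds of Picard rank one \cite{LiFano}, hence on smooth hypersurfaces of degree at most four.

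For quintic threefolds, the main theorem of Li's paper \cite[Theorem 2.8, also stated as Theorem 1.2]{LiQ} gives the inequality in the range
\begin{equation}\label{eq:range}
\alpha>\tfrac12\beta^2+\tfrac12(\beta-\lfloor\beta\rfloor)(\lfloor\beta\rfloor+1-\beta).
\end{equation}
In this paper we prove the following statement, which contains that theorem. The notation is recalled in Section \ref{sec:back}.

\begin{Thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $X\subset\bP^4_\C$ be a smooth hypersurface of any degree, with hyperplane class $H$. If $\alpha>\frac12\beta^2$ and $E$ is $\nab$-tilt semistable, then
\[
(2\alpha-\beta^2)\db(E)+4\bigl(H\ch_2^{\beta H}(E)\bigr)^2-6H^2\ch_1^{\beta H}(E)\ch_3^{\beta H}(E)\geq0.
\]
\end{Thm}

Li's proof starts from a Clifford type bound for vector bundles on curves of type $(2,2,5)$, obtained by wall-crossing on a del Pezzo surface. Two applications of a restriction theorem turn it into a sharpened bound for $\ch_2$ on the quintic. The bound for $\ch_3$ then follows from a reduction to Brill--Noether stable objects and a case analysis. We bypass these intermediate results: they are neither used nor reproved here.

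Later work on this inequality for the quintic has kept that outline. Xu \cite{Xu} improves the bound for $\ch_2$ using the Clifford type bounds for plane curves in \cite{FL}, and Liu and Mao \cite{LM} extend Li's argument to singular quintics in the range \eqref{eq:range}. Feyzbakhsh, Koseki, Liu and Rekuski \cite{FKLR} need less information about curves, but allow a correction term in the inequality. In another direction, stability conditions are now known to exist on every smooth projective variety \cite{LiAll}. This has led to a weak form of the conjecture on all threefolds \cite{CF} and to forms with a correction term \cite{LLPZ,Rek}; see also \cite{OAI} for large volume. These general statements do not give the uncorrected inequality throughout \eqref{eq:range}. To our knowledge, Theorem \ref{thm:intro} is new for quintics outside that range, and in every degree greater than five.

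\medskip
\textbf{Stability conditions on smooth hypersurfaces:} For real numbers $a<b$, let $\cA_{a,b}$ be the double-tilted heart defined in Section \ref{sec:second}. For $\lambda>0$, the heart $\cA_{\beta-\lambda,\beta+\lambda}$ is the one denoted $\cA^{\lambda,\beta}(X)$ in \cite{BMS}. Put
\[
Z^{\xi,\eta}_{\lambda,\beta}\coloneqq\bigl(-\ch_3^{\beta H}+\eta H\ch_2^{\beta H}+\xi H^2\ch_1^{\beta H}\bigr)+i\bigl(H\ch_2^{\beta H}-\tfrac{\lambda^2}2H^3\ch_0\bigr).
\]
By \cite[Theorems 8.2 and 8.6, Proposition 8.10]{BMS}, the inequality of Theorem \ref{thm:intro} has the following consequence.

\begin{Cor}
On every smooth hypersurface $X\subset\bP^4_\C$, the pairs $(Z^{\xi,\eta}_{\lambda,\beta},\cA_{\beta-\lambda,\beta+\lambda})$ with $\lambda>0$ and $\xi>\frac{\lambda^2}6+\frac12|\eta|\lambda$ form a continuous family of Bridgeland stability conditions. The family is a slice for the action of $\widetilde{\mathrm{GL}}{}_2^+(\R)$ on an open subset of the stability manifold.
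\end{Cor}

For quintics this is \cite[Theorem 1.3]{LiQ}, without its hypothesis $\lambda^2+(\beta-\lfloor\beta\rfloor-\frac12)^2>\frac14$.

\subsection{Organisation and approach}
Let $n$ be the degree of $X$, and let $\pi\colon X\to\bP^3$ be a general projection. Pushing forward destroys semistability, so we replace the conjecture by an inequality $\Psi(E)\leq0$ that also makes sense for unstable objects. The function $\Psi$ is invariant under twisting and superadditive on exact triangles. On the cover of $\bP^3$ that orders the $n$ points in a fibre of $\pi$, the object $\pi_*E$ becomes an iterated extension of $n$ twisted conjugates of $E$. This leads to
\[
n\Psi(E)\leq\Psi(\pi_*E)\leq0,
\]
where the second inequality comes from Serre duality on $\bP^3$. The steps depend on each other as follows:
\[
\text{Proposition \ref{prop:P3}}\xRightarrow{\ \text{Proposition \ref{prop:tower}}\ }\text{Theorem \ref{thm:psi}}\xRightarrow{\ \text{Proposition \ref{prop:reduce}}\ }\text{Theorem \ref{thm:main}}.
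\]
Section \ref{sec:back} fixes notation and defines $\Psi$. The facts about stability that we quote are all listed in Proposition \ref{prop:standard}. Section \ref{sec:main} deduces the main theorem from $\Psi\leq0$. Section \ref{sec:P3} proves $\Psi\leq0$ on $\bP^3$, and Section \ref{sec:hyp} transfers it to $X$.

Several ideas come from earlier work. The closest is \cite{LiAll}, which builds on \cite{Pol}. There Li descends stability conditions along $(\bP^1)^n\to\bP^n$ by filtering the fibre product by twisted graphs, and by using that negative twists do not raise phases. Parts (a) and (b) of Proposition \ref{prop:tower} adapt this argument. Indexing t-structures by the roots of a polynomial, and comparing them as the roots move, follows \cite{LiReal}. Lemma \ref{lem:mono} is a comparison of this kind, and is related to Bertram's nested wall theorem \cite{Maci}. The use of Serre duality in Section \ref{sec:P3} is as in \cite{LiFano,BMSZ}, and the convexity step there is knot insertion for splines \cite{Boe}. Lemma \ref{lem:smooth} is a case of the theorems on general projections in \cite{Mat,GP}; we include a proof. What we add is the function $\Psi$ and its behaviour under pushforward.

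\section{Background: tilt-stability and the second tilt}\label{sec:back}

\subsection{Tilt-stability: notation and conventions}
Let $Y$ be a smooth connected complex projective threefold with an ample divisor $H$. Functors are derived, $E(m)\coloneqq E\otimes\cO_Y(mH)$, and $\ch^{\beta H}\coloneqq e^{-\beta H}\ch$. We pair real polynomials of degree at most three with objects of $D^b(Y)$ by
\[
\Bigl\langle\sum_ic_ix^i,E\Bigr\rangle\coloneqq\frac1{H^3}\sum_ii!\,c_i\,H^{3-i}\ch_i(E).
\]
Thus
\[
\langle f,\cO_Y(m)\rangle=f(m),\qquad\langle f(x),E(m)\rangle=\langle f(x+m),E\rangle,\qquad\langle(x-\beta)^i,E\rangle=\frac{i!\,H^{3-i}\ch_i^{\beta H}(E)}{H^3}.
\]
We write $v_a$, $v_{a,b}$ and $v_{a,b,c}$ for the pairings with $x-a$, $(x-a)(x-b)$ and $(x-a)(x-b)(x-c)$.

The slope of a sheaf is $\mu_H=H^2\ch_1/(H^3\ch_0)$, with value $+\infty$ on torsion sheaves. The largest and smallest slopes of its Harder--Narasimhan factors are $\mu_H^+$ and $\mu_H^-$. For $\beta\in\R$ there is a bounded t-structure
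\begin{align*}
D^{\leq0}_\beta&=\{E\mid\cH^i(E)=0\text{ for }i>0,\ \mu_H^-(\cH^0(E))>\beta\},\\
D^{\geq0}_\beta&=\{E\mid\cH^i(E)=0\text{ for }i<-1,\ \mu_H^+(\cH^{-1}(E))\leq\beta\},
\end{align*}
where slope conditions on a zero object are vacuous. Its heart is denoted by $\Coh^\beta(Y)$, and $v_\beta\geq0$ on this heart. For $\alpha>\frac12\beta^2$, the tilt-slope of $E\in\Coh^\beta(Y)$ is
\[
\nab(E)\coloneqq\frac{H\ch_2(E)-\alpha H^3\ch_0(E)}{H^2\ch_1^{\beta H}(E)},
\]
with value $+\infty$ when $v_\beta(E)=0$. These are the parameters of \cite[Section 2]{LiQ}.

\begin{Def}
An object $E\in\Coh^\beta(Y)$, or any shift of it, is \emph{$\nab$-tilt semistable} if $\nab(A)\leq\nab(E/A)$ for all subobjects $0\neq A\subsetneq E$. We set $\db\coloneqq(H^2\ch_1)^2-2H^3\ch_0\cdot H\ch_2$ and
\[
Q_{\alpha,\beta}\coloneqq(2\alpha-\beta^2)\db+4(H\ch_2^{\beta H})^2-6H^2\ch_1^{\beta H}\ch_3^{\beta H}.
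\]
\end{Def}

We use the following standard facts.

\begin{Prop}\label{prop:standard}
Let $\alpha>\frac12\beta^2$.
\begin{enumerate}
\item A torsion-free slope semistable sheaf $G$ of slope $\mu$ has $\db(G)\geq0$. Equivalently, $v_{a,b}(G)\leq\rk(G)(\mu-a)(\mu-b)$ for all $a,b\in\R$.
\item If $\pi\colon Y'\to Y$ is a finite morphism of smooth projective threefolds and $G$ is as in \textup{(a)}, then $\pi^*G$ is slope semistable with respect to $\pi^*H$.
\item Objects of $\Coh^\beta(Y)$ have Harder--Narasimhan filtrations with respect to $\nab$.
\item The line bundles $\cO_Y(m)$ are $\nab$-tilt semistable.
\end{enumerate}
\end{Prop}

Part (a) is the Bogomolov inequality \cite[Theorem 7.3.1]{HL} combined with the Hodge index theorem, and (b) is \cite[Lemma 3.2.2]{HL}. For (c), see \cite[Lemma 3.2.4]{BMT} and \cite[Appendix B]{BMS}. For (d), see \cite[Corollary 3.11]{BMS}. Our goal is the following.

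\begin{Thm}\label{thm:main}
Let $X\subset\bP^4_\C$ be a smooth hypersurface with hyperplane class $H$. Then $Q_{\alpha,\beta}(E)\geq0$ for all $\alpha>\frac12\beta^2$ and all $\nab$-tilt semistable objects $E$.
\end{Thm}

Suppose that $E\in\Coh^\beta(Y)$ has $v_\beta(E)=0$. Then $\cH^0(E)$ has dimension at most one, and $\cH^{-1}(E)$ is zero or semistable of slope $\beta$. Proposition \ref{prop:standard}(a) gives
\begin{equation}\label{eq:infinite}
\ch_0(E)\leq0\leq v_{\beta,\beta}(E),
\end{equation}
and both numbers vanish only if $E$ is a sheaf with finite support.

\subsection{The second tilt}\label{sec:second}
Given $a<\beta<b$, define $\alpha$ by $2\alpha-\beta^2=(\beta-a)(b-\beta)$. Equivalently,
\begin{equation}\label{eq:chord}
(x-a)(x-b)=x^2-2\alpha-(a+b)(x-\beta).
\end{equation}
For nonzero $E\in\Coh^\beta(Y)$ we have
\begin{equation}\label{eq:sign}
\nab(E)>\tfrac{a+b}2\iff v_{a,b}(E)>0\text{ or $E$ is a sheaf with finite support.}
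\end{equation}
When $v_\beta(E)>0$, this follows from \eqref{eq:chord}. When $v_\beta(E)=0$, we have $v_{a,b}(E)=v_{\beta,\beta}(E)-(2\alpha-\beta^2)\ch_0(E)$, so both sides hold by \eqref{eq:infinite}.

By Proposition \ref{prop:standard}(c), there is a torsion pair in $\Coh^\beta(Y)$ given by
\begin{align*}
\cT&=\{E\mid\text{all nonzero quotients of $E$ have }\nab>\tfrac{a+b}2\},\\
\cF&=\{E\mid\text{all nonzero subobjects of $E$ have }\nab\leq\tfrac{a+b}2\}.
\end{align*}
Let $\cU_{a,b}$ be the extension closure of $\cT$ and $D_\beta^{\leq-1}$, and let $\cV_{a,b}$ be that of $\cF$ and $D_\beta^{\geq1}$. These are the parts in degrees $\leq0$ and $\geq1$ of the tilted t-structure \cite{HRS}. In particular $\cV_{a,b}=\cU_{a,b}^\perp$ and $\cU_{a,b}={}^\perp\cV_{a,b}$. We write $\tau_{a,b}\colon D^b(Y)\to\cU_{a,b}$ for the truncation functor. The heart $\cA_{a,b}$ is the extension closure of $\cT$ and $\cF[1]$, and $v_{a,b}\geq0$ on it by \eqref{eq:sign}.

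\begin{Lem}\label{lem:mono}
\leavevmode
\begin{enumerate}
\item For every $\gamma\in[a,b]$ we have $\cU_{a,b}\subset D_\gamma^{\leq0}$ and $\cV_{a,b}\subset D_\gamma^{\geq0}$.
\item The categories $\cU_{a,b}$ and $\cV_{a,b}$ do not depend on $\beta\in(a,b)$. If $a'<b'$ satisfy $a'\leq a$ and $b'\leq b$, then $\cU_{a,b}\subset\cU_{a',b'}$ and $\cV_{a',b'}\subset\cV_{a,b}$.
\item We have $\cU_{a,b}(1)\subset\cU_{a,b}$ and $\cV_{a,b}(-1)\subset\cV_{a,b}$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) Let $E\in\cT$, and let $G$ be the last Harder--Narasimhan factor of $\cH^0(E)$. It is a quotient of $E$ in $\Coh^\beta(Y)$. If its slope $\mu$ is finite, then $0<v_{a,b}(G)\leq\rk(G)(\mu-a)(\mu-b)$. As $\mu>\beta>a$, we get $\mu>b$.

Similarly, let $E\in\cF$, and let $G$ be the first factor of $\cH^{-1}(E)$, of slope $\mu\leq\beta<b$. Then $G[1]$ is a subobject of $E$, so $v_{a,b}(G)\geq0$ and hence $\mu\leq a$. The inclusions $D_\beta^{\leq-1}\subset D_\gamma^{\leq0}$ and $D_\beta^{\geq1}\subset D_\gamma^{\geq0}$ hold by definition.

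(b) Assume first that $a<b'$, and take any $\beta,\beta'\in(a,b')$. Construct $\cT,\cU$ from $(a,\beta,b)$, and $\cF',\cU',\cV'$ from $(a',\beta',b')$. Given $E\in\cU$, take the triangle $A\to E\to B$ with $A\in\cU'$ and $B\in\cV'$. By (a), $A[1]\in D_\beta^{\leq-1}\subset\cU$, so $B\in\cU\cap\cV'$. By (a) again, $B\in\Coh^\gamma(Y)$ for all $\gamma\in[a,b']$. It follows that $B\in\cT\cap\cF'$ and
\[
v_{a',b'}(B)=v_{a,b}(B)+(b-b')v_a(B)+(a-a')v_{b'}(B)\geq v_{a,b}(B).
\]
By \eqref{eq:sign}, this forces $B=0$. Thus $\cU\subset\cU'$.

The case $(a',b')=(a,b)$ gives independence of $\beta$. For general $(a',b')$, move linearly from $(a,b)$ to $(a',b')$ in steps so small that consecutive intervals overlap. The statements about $\cV$ follow by taking orthogonals.

(c) By construction, $\cU_{a,b}(m)=\cU_{a+m,b+m}$ and $\cV_{a,b}(m)=\cV_{a+m,b+m}$. Now apply (b).
\end{proof}

\subsection{A superadditive function}
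A \emph{grid} is a union $T\subset\R$ of finitely many cosets of $\Z$, one of which is $\Z$ itself. List its elements in increasing order as $(t_k)_{k\in\Z}$. We abbreviate the subscript $(t_k,t_{k+1})$ on $\cU,\cV,\cA,\tau$ to $k$, and put
\begin{align*}
f_k&\coloneqq(x-t_{k-1})(x-t_k)(x-t_{k+1}),\\
g_k&\coloneqq f_k-f_{k+1}=(t_{k+2}-t_{k-1})(x-t_k)(x-t_{k+1}).
\end{align*}
Since $\cU_k\subset\cU_{k-1}$, we have $\tau_k\tau_{k-1}=\tau_k$. So every object $E$ gives triangles
\[
\tau_kE\to\tau_{k-1}E\to\gr_kE,\qquad\gr_kE\in\cU_{k-1}\cap\cV_k.
\]

\begin{Def}
An object $E\in D^b(Y)$ is \emph{admissible} if $E\in\cU_k$ for $k\ll0$ and $E\in\cV_k$ for $k\gg0$. In that case only finitely many $\gr_kE$ are nonzero, and we set
\[
\Psi(E)=\Psi_T(E)\coloneqq\sum_k\langle f_k,\gr_kE\rangle.
\]
\end{Def}

If $E$ is admissible and lies in $\cU_{l-1}$, summation by parts gives
\begin{equation}\label{eq:abel}
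\Psi(E)=\langle f_l,E\rangle-\sum_{k\geq l}\langle g_k,\tau_kE\rangle.
\end{equation}

\begin{Lem}\label{lem:psi}
\leavevmode
\begin{enumerate}
\item If $E$ is admissible, then so is $E(m)$, and $\Psi(E(m))=\Psi(E)$.
\item If $E'\to E\to E''$ is an exact triangle with $E'$ and $E''$ admissible, then $E$ is admissible and $\Psi(E)\geq\Psi(E')+\Psi(E'')$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) Choose $N$ such that $t_{k+N}=t_k+m$ for all $k$. Then $\gr_{k+N}(E(m))=(\gr_kE)(m)$ and $f_{k+N}(x+m)=f_k(x)$.

(b) The categories $\cU_k$ and $\cV_k$ are closed under extensions, so $E$ is admissible. Cut off the long exact cohomology sequence for the heart $\cA_k$ after degree zero:
\[
\cdots\to\cH^0_{\cA_k}(E')\to\cH^0_{\cA_k}(E)\to\cH^0_{\cA_k}(E'')\to I_k\to0.
\]
This gives $[\tau_kE]=[\tau_kE']+[\tau_kE'']-[I_k]$ in the Grothendieck group. As $I_k\in\cA_k$, we have $\langle g_k,I_k\rangle\geq0$. Now apply \eqref{eq:abel} to the three objects with the same $l\ll0$.
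\end{proof}

\section{Proof of the main result}\label{sec:main}

Theorem \ref{thm:psi} below says that $\Psi\leq0$ on a smooth hypersurface. Granting this, Theorem \ref{thm:main} follows from the next proposition.

\begin{Prop}\label{prop:reduce}
Suppose that $\Psi_T(E)\leq0$ for every grid $T$ and every admissible $E\in D^b(Y)$. Then $Q_{\alpha,\beta}(E)\geq0$ for all $\alpha>\frac12\beta^2$ and all $\nab$-tilt semistable objects $E$.
\end{Prop}

\begin{proof}
We may assume that $E\in\Coh^\beta(Y)$. Write $e_i=\langle(x-\beta)^i,E\rangle$ and $\rho=2\alpha-\beta^2$, so that
\begin{equation}\label{eq:Q}
Q_{\alpha,\beta}(E)/(H^3)^2=\rho(e_1^2-e_0e_2)+e_2^2-e_1e_3.
\end{equation}
If $e_1=0$, this is nonnegative by \eqref{eq:infinite}. Assume from now on that $e_1>0$, and put $\nu=\nab(E)$.

\emph{Step 1: a linear form of the inequality.} The polynomial $x^2-2\alpha-2\nu(x-\beta)$ is negative at $\beta$, so it has roots $a<\beta<b$. They satisfy \eqref{eq:chord}, $a+b=2\nu$ and $v_{a,b}(E)=0$. With $\theta=a+b-2\beta$ we have
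\[
v_{a,b}(E)=e_2-\theta e_1-\rho e_0,\qquad v_{a,b,\beta}(E)=e_3-\theta e_2-\rho e_1.
\]
Hence \eqref{eq:Q} equals $e_2v_{a,b}(E)-e_1v_{a,b,\beta}(E)=-e_1v_{a,b,\beta}(E)$. Moreover, $v_{a,b,c}(E)$ is independent of $c$, because $v_{a,b}(E)=0$. So it suffices to show that $v_{a,b,c}(E)\leq0$ for one real number $c$.

Semistability gives $E\in\cV_{a,b}$. Replacing $\nu$ by $\nu-\epsilon$ in the polynomial, with $\epsilon>0$, gives roots $a_\epsilon<a$ and $\beta<b_\epsilon<b$, and semistability gives $E\in\cU_{a_\epsilon,b_\epsilon}$. These roots tend to $a$ and $b$ as $\epsilon\to0$. By Lemma \ref{lem:mono}(b), for $a'<b'$ we obtain
\begin{equation}\label{eq:position}
E\in\cU_{a',b'}\ \text{ if }a'<a\text{ and }b'<b,\qquad E\in\cV_{a',b'}\ \text{ if }a'\geq a\text{ and }b'\geq b.
\end{equation}

\emph{Step 2: the truncations between $a$ and $b$.} Put $p=v_a(E)/(b-a)$. We claim that
\begin{equation}\label{eq:trunc}
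v_{s,t}(\tau_{s,t}E)\leq p\,(b-s)(b-t)\qquad\text{for }a\leq s<t\leq b.
\end{equation}
Fix $\gamma\in(s,t)$. By \eqref{eq:position} and Lemma \ref{lem:mono}(a), $E$ lies in $\Coh^\gamma(Y)$. We construct all t-structures in this step by tilting that heart. In particular, $A\coloneqq\tau_{s,t}E$ is a subobject of $E$ in $\Coh^\gamma(Y)$.

For $a'<a$ and $\gamma<b'<b$, the object $E$ lies in the torsion class for $(a',b')$, so $v_{a',b'}(E/A)\geq0$. Letting $(a',b')\to(a,\gamma)$ gives
\[
v_{a,\gamma}(A)\leq v_{a,\gamma}(E)=v_{a,b}(E)+(b-\gamma)v_a(E)=p\,(b-a)(b-\gamma).
\]
For $u\in[a,\gamma)$, the object $E$ lies in the torsion-free class for $(u,b)$, so $v_{u,b}(A)\leq0$.

Now set $\lambda=\frac{(b-s)(b-t)}{(b-a)(b-\gamma)}\geq0$. The polynomial $(x-s)(x-t)-\lambda(x-a)(x-\gamma)$ is nonnegative at $a$, negative at $\gamma$, and zero at $b$. It therefore equals $\kappa(x-u)(x-b)$ for some $u\in[a,\gamma)$ and $\kappa>0$. Thus
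\[
v_{s,t}(A)=\lambda v_{a,\gamma}(A)+\kappa v_{u,b}(A)\leq p\,(b-s)(b-t).
\]

\emph{Step 3: summation.} Take the grid $T=\Z\cup(a+\Z)\cup(b+\Z)$, and write $a=t_l$ and $b=t_m$. By \eqref{eq:position}, $E$ is admissible, lies in $\cU_{l-1}$, and has $\tau_kE=0$ for $k\geq m$. For $l\leq k<m$, inequality \eqref{eq:trunc} says that $\langle g_k,\tau_kE\rangle\leq p\,g_k(b)$. Since $\sum_{k=l}^{m-1}g_k(b)=f_l(b)-f_m(b)=f_l(b)$, formula \eqref{eq:abel} gives
\[
0\geq\Psi(E)\geq\langle f_l,E\rangle-p\,f_l(b)=\Bigl\langle f_l(x)-f_l(b)\frac{x-a}{b-a},\,E\Bigr\rangle.
\]
The last polynomial is a monic cubic vanishing at $a$ and $b$. So the right-hand side is $v_{a,b,c}(E)$ for some real $c$, as required.
\end{proof}

\section{The inequality on projective space}\label{sec:P3}

We first prove $\Psi\leq0$ on $\bP^3$, with $H$ the class of a plane.

\begin{Prop}\label{prop:P3}
For every grid and every admissible $E\in D^b(\bP^3)$, we have $\Psi(E)\leq0$.
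\end{Prop}

\begin{proof}
Let $a<b<c$ be consecutive points of the grid, and let $A\in\cU_{a,b}\cap\cV_{b,c}$. By the definition of $\Psi$, it suffices to show that $v_{a,b,c}(A)\leq0$.

Let $j$ be an integer with $j-4<a$ and $j>c$. By Proposition \ref{prop:standard}(d) and \eqref{eq:sign}, we have $\cO(j)\in\cU_{b,c}$ and $\cO(j-4)[1]\in\cV_{a,b}$. Hence the group
\[
\Hom(\cO(j),A[i])\cong\Hom(A,\cO(j-4)[3-i])^*
\]
vanishes for $i\leq0$ and for $i\geq2$. By Riemann--Roch,
\begin{equation}\label{eq:RR}
v_{j-3,j-2,j-1}(A)=6\chi(A(-j))\leq0.
\end{equation}

For a set $S\subset\R$ obtained from $\Z$ by adding finitely many points, consider the statement
\[
v_{s_1,s_2,s_3}(A)\leq0\quad\text{whenever $s_0<\dots<s_4$ are consecutive in $S$, with $s_0<a$ and $s_4>c$.}
\]
For $S=\Z$ this is \eqref{eq:RR}. Assume it for $S$, let $u\notin S$, and take such points $s_0,\dots,s_4$ in $S\cup\{u\}$.
\begin{itemize}
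\item If $u\notin\{s_1,s_2,s_3\}$, then $s_1,s_2,s_3$ are consecutive in $S$. Their predecessor is at most $s_0$ and their successor is at least $s_4$, so the assumption applies.
\item If $\{s_1,s_2,s_3\}=\{u,y,z\}$ with $y<z$, then $s_0,y,z,s_4$ are consecutive in $S$. The assumption applies to both triples $(s_0,y,z)$ and $(y,z,s_4)$. Since $x-u$ is a convex combination of $x-s_0$ and $x-s_4$, we get $v_{u,y,z}(A)\leq0$.
\end{itemize}
By induction, the statement holds for $S=\Z\cup\{a,b,c\}$. The grid contains $\Z$, so $a,b,c$ are consecutive in this set, and $v_{a,b,c}(A)\leq0$.
\end{proof}

\section{The inequality on hypersurfaces}\label{sec:hyp}

Let $X=\{F=0\}\subset\bP^4$ be smooth of degree $n$. Choose $p\in\C^5$ with $F(p)\neq0$, and a complement $\C^4$ to the line $\C p$. For $y\in\C^4$, the polynomial $F(y+zp)/F(p)$ is monic of degree $n$ in $z$. For $0\leq j\leq n$, let $X_j\subset\bP^{3+j}$ be the closed subscheme, in the coordinates $(y,z_1,\dots,z_j)$, on which this polynomial is divisible by $(z-z_1)\cdots(z-z_j)$. On $X_j$ we can write
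\[
F(y+zp)=F(p)\,(z-z_1)\cdots(z-z_j)\,F_j(z),
\]
with $F_j$ monic of degree $n-j$.

We have $X_0=\bP^3$ and $X_1=X$. The scheme $X_{j+1}$ is the divisor $\{F_j(z_{j+1})=0\}$ in the total space of $\cO_{X_j}(1)$. So the projection
\[
\pi_j\colon X_{j+1}\to X_j
\]
is finite and flat of degree $n-j$, with relative dualizing sheaf $\cO(n-j-1)$. Each $X_j$ is a three-dimensional complete intersection, hence connected. We polarize it by the hyperplane class $H$, which is compatible with the maps $\pi_j$.

\begin{Lem}\label{lem:smooth}
For general $p$, all the $X_j$ are smooth.
\end{Lem}

\begin{proof}
Regularity descends along faithfully flat maps, so it suffices to treat $X_n$. Its $n$ equations are the coefficients of $1,z,\dots,z^{n-1}$ in
\begin{equation}\label{eq:split}
F(y+zp)=F(p)\prod_{i=1}^n(z-z_i).
\end{equation}
At a solution, call this polynomial $g(z)$ and put $h=\gcd(g,g')$. By the Jacobian criterion, $X_n$ is smooth at that point if the polynomials $g/(z-z_i)$ and $\partial_wF(y+zp)$, for $w\in\C^4$, span all polynomials of degree less than $n$. By Lagrange interpolation, the $g/(z-z_i)$ span the multiples of $h$ of degree less than $n$. These include $g'=\partial_pF(y+zp)$. So the spanning condition is equivalent to the surjectivity of
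\[
\delta\colon\C^5\to\C[z]/(h),\qquad w\mapsto\partial_wF(y+zp).
\]

Consider the variety of all solutions $(p,y,z_1,\dots,z_n)$ of \eqref{eq:split} with $F(p)\neq0$ and $y\in\C^5\setminus\C p$. Let $B$ be the closed subset where the spanning condition fails. We must show that the projection $B\to\C^5$ to the coordinate $p$ is not dominant.

If it were, generic smoothness would give a holomorphic section $p\mapsto(p,y(p),z_1(p),\dots,z_n(p))$ of $B$ over a small open set. Let $M$ be the differential of $y(p)$ at a point of this set. Differentiate \eqref{eq:split} along the section in a direction $w\in\C^5$. The derivative of the right-hand side is divisible by $h$, so
\[
\delta(Mw)+z\,\delta(w)=0.
\]
Thus the image of $\delta$ is an ideal. It is proper, so it lies in $(z-z_i)$ for some root $z_i$ of $h$. Then all partial derivatives of $F$ vanish at $y+z_ip\neq0$, which contradicts the smoothness of $X$.
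\end{proof}

Fix such a point $p$, and fix a grid. In the next statement, $\cU$ and $\cV$ denote $\cU_{a,b}$ and $\cV_{a,b}$ on the relevant threefold, for arbitrary $a<b$.

\begin{Prop}\label{prop:tower}
Let $0\leq j<n$, and write $\pi=\pi_j$ and $d=n-j$.
\begin{enumerate}
\item We have $(\pi_*\cU)(d-1)\subset\cU$ and $\pi_*\cV\subset\cV$.
\item We have $\pi^*\cU\subset\cU$ and $\pi^*\cV\subset\cV$. Moreover, $\pi^*$ preserves admissibility and the value of $\Psi$.
\item If $E\in D^b(X_{j+1})$ is admissible, then so is $\pi_*E$, and $\Psi(\pi_*E)\geq d\,\Psi(E)$.
\end{enumerate}
\end{Prop}

\begin{proof}
The pairing is normalized by $H^3$, so $\langle f,\pi^*A\rangle=\langle f,A\rangle$. By flatness and Proposition \ref{prop:standard}(b), $\pi^*$ maps $\Coh^\beta(X_j)$ to $\Coh^\beta(X_{j+1})$, and hence commutes with cohomology for these hearts. It takes nonzero subobjects and quotients to nonzero subobjects and quotients of the same tilt-slope. The definitions of $\cT$ and $\cF$ therefore give
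\begin{equation}\label{eq:reflect}
\pi^*A\in\cU\implies A\in\cU,\qquad\pi^*A\in\cV\implies A\in\cV.
\end{equation}

We now use induction on $d$. For $d=1$ the map $\pi$ is an isomorphism. Let $d\geq2$, and write $\varpi=\pi_{j+1}$, which has degree $d-1$. Let $\sigma$ be the involution of $X_{j+2}$ that exchanges $z_{j+1}$ and $z_{j+2}$. It preserves $H$, hence also $\cU$, $\cV$ and $\Psi$.

Over its first factor, the fibre product $P=X_{j+1}\times_{X_j}X_{j+1}$ is defined by the equation
\[
F_j(z_{j+2})=(z_{j+2}-z_{j+1})F_{j+1}(z_{j+2})=0.
\]
The two factors on the right define the diagonal $\Delta$ and $X_{j+2}$. So there is an exact sequence
\[
0\to\cO_{X_{j+2}}(-1)\xrightarrow{\ z_{j+2}-z_{j+1}\ }\cO_P\to\cO_\Delta\to0.
\]
The two projections of $P$ restrict on $X_{j+2}$ to $\varpi$ and $\varpi\sigma$. Given $E\in D^b(X_{j+1})$, tensor the sequence with the pullback of $E$ from the second factor, and push forward to the first. Flat base change gives an exact triangle
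\begin{equation}\label{eq:triangle}
E'(-1)\to\pi^*\pi_*E\to E,\qquad\text{where }E'\coloneqq\varpi_*\sigma^*\varpi^*E.
\end{equation}

(a) If $E\in\cV$, then $E'\in\cV$ by induction. By Lemma \ref{lem:mono}(c) and \eqref{eq:triangle}, $\pi^*\pi_*E\in\cV$. If $E\in\cU$, then $E'(d-2)\in\cU$ by induction, and $E(d-1)\in\cU$ by Lemma \ref{lem:mono}(c). Twisting \eqref{eq:triangle} by $d-1$ gives $\pi^*\pi_*E(d-1)\in\cU$. In both cases we conclude by \eqref{eq:reflect}.

(b) Adjunction and Grothendieck duality give
\[
\Hom(\pi^*A,E)=\Hom(A,\pi_*E),\qquad\Hom(E,\pi^*A)=\Hom(\pi_*E(d-1),A).
\]
By (a), the first group vanishes for $A\in\cU$ and $E\in\cV$, and the second vanishes for $E\in\cU$ and $A\in\cV$. This proves the two inclusions. Hence $\pi^*$ commutes with every $\tau_k$, and the remaining assertion follows.

(c) By induction, $E'$ is admissible and
\[
\Psi(E')\geq(d-1)\Psi(\sigma^*\varpi^*E)=(d-1)\Psi(E).
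\]
By \eqref{eq:triangle} and \eqref{eq:reflect}, $\pi_*E$ is admissible. Part (b) and Lemma \ref{lem:psi} now give
\[
\Psi(\pi_*E)=\Psi(\pi^*\pi_*E)\geq\Psi(E')+\Psi(E)\geq d\,\Psi(E).\qedhere
\]
\end{proof}

\begin{Thm}\label{thm:psi}
Let $X\subset\bP^4_\C$ be a smooth hypersurface. For every grid and every admissible $E\in D^b(X)$, we have $\Psi(E)\leq0$.
\end{Thm}

\begin{proof}
Propositions \ref{prop:tower}(c) and \ref{prop:P3} give $n\Psi(E)\leq\Psi(\pi_{0*}E)\leq0$.
\end{proof}

Together with Proposition \ref{prop:reduce}, this completes the proof of Theorem \ref{thm:main}.

\begin{Rem}[Other covers of $\bP^3$]
The proof of Proposition \ref{prop:tower} also applies when the variable $z$ has weight $m\geq1$, provided that $X_n$ is smooth: every twist is multiplied by $m$. For $n=2$ we have $X_2\cong X_1$, so no analogue of Lemma \ref{lem:smooth} is needed. Hence Theorem \ref{thm:main} also holds for every smooth connected double cover of $\bP^3$, with $H$ the pullback of a plane. This includes the Calabi--Yau double covers branched along a smooth octic surface.
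\end{Rem}

\end{document}
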